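\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[bookmarksnumbered=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fe}{\mathfrak{e}}
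\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\begin{document}
\title{Absence of crystallization in the zero-range Fermi gas\\ at every scattering length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional Fermi gas with two spin states, equal masses, equal chemical potentials and a contact interaction. The interaction is regularized at a length $\eps$, which tends to zero after the thermodynamic limit. We prove that this gas does not crystallize. For every scattering length, including the unitary point, every chemical potential and every temperature $T\geq 0$, the spin-up and spin-down densities of any state of almost minimal free energy are almost invariant under bounded translations. In particular, equilibrium states have no Bragg peaks. This excludes crystals, quasicrystals, supersolids, and charge and spin density waves. No expansion in the gas parameter is used. The proof combines a Lee--Yang theorem in a pairing field with Marcinkiewicz's theorem, rotation invariance and, at $T=0$, Galilean invariance in imaginary time.
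\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Lambda=(\R/L\Z)^3$. We are interested in $N_\up$ fermions at positions $x_i\in\Lambda$ and $N_\dn$ fermions at positions $y_k\in\Lambda$, with a zero-range interaction of scattering length $a$ between the two species. We write $\alpha=1/a\in\R$, so that $\alpha=0$ is the unitary gas. A contact interaction in three dimensions has to be regularized. We choose a regularization that is local and rotation invariant:
\begin{equation}\label{eq:H}
H=\sum_{i=1}^{N_\up}h(-i\nabla_{x_i})+\sum_{k=1}^{N_\dn}h(-i\nabla_{y_k})-U\sum_{i,k}\delta(x_i-y_k),\qquad h(p)=|p|^2+\eps^2|p|^4,
\end{equation}
where $\eps>0$ is small and
\begin{equation}\label{eq:U}
\frac1U=\int_{\R^3}\frac{dp}{(2\pi)^3}\frac{1}{2h(p)}-\frac{\alpha}{8\pi}=\frac1{8\pi}\Big(\frac1\eps-\alpha\Big).
\end{equation}
The inverse of the two-body $T$-matrix at energy $-2\kappa^2$ and zero total momentum is then $(\alpha-\kappa)/8\pi+\mathcal O(\eps\kappa^2)$. Thus the scattering length equals $a$ for every $\eps$, and $\eps\to0$ is the zero-range limit. As $\alpha$ runs through $\R$, this limit describes the BCS--BEC crossover \cite{Zw}.

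Most rigorous results on Fermi gases with short-range forces in three dimensions concern small values of $\rho|a|^3$, where $\rho$ is the density. For repulsive potentials, the term of order $a\rho^2$ in the ground state energy was derived in \cite{LSS}, see also \cite{FGHP}. Giacomelli \cite{Gia} obtained a remainder of the optimal order, and the formula of Huang and Yang \cite{HY} was proved in \cite{GHNS24,GHNS25}. Far less is known when $\rho|a|^3$ is not small. For point interactions, stability with a single impurity was shown in \cite{MS}. Stability for all particle numbers and the existence of the thermodynamic limit were established only recently by Goto \cite{Goto}.

The physical theory of these systems, from the Huang--Yang expansion to the equation of state at unitarity, takes for granted that the system is a homogeneous fluid. Energy asymptotics cannot decide this. For instance, \cite[Theorem 2.2]{Gia} bounds the density of particles outside the Fermi ball by $C\rho^{4/3}$. It follows that a density wave must have small amplitude as $\rho\to0$, but not that its amplitude vanishes at any given $\rho a^3$.

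Density waves do occur in closely related situations. Overhauser \cite{Ov} showed that the Fermi sea of the electron gas is unstable towards them in Hartree--Fock theory. A crystal has been predicted for quasi-two-dimensional zero-range mixtures with a large mass ratio \cite{Pet}. The half-filled attractive Hubbard model, a lattice version of \eqref{eq:H}, has a charge density wave whenever its repulsive partner has N\'eel order. The general theorems that exclude crystals \cite{Mer,FP} are restricted to positive temperature and to at most two dimensions.

In this paper we prove that the zero-range gas has no density wave of any kind, at any scattering length and any temperature. To our knowledge this was not known for the ground state even at weak coupling.

The argument rests on two positivity properties of the contact attraction. The first is Lieb's spin-reflection positivity \cite{Lieb}. It is the basis of \cite{Goto}, and Kubo and Kishi \cite{KK} used it to bound the spin susceptibility of the attractive Hubbard model. The second is a Lee--Yang theorem in a pairing field, found for lattice fermions by Rayudu, Misawa, Zhao and Takahashi \cite{RMZT}. Both properties also hold in the half-filled Hubbard model, so they cannot exclude a crystal on their own. The new step is to combine them with the continuous symmetries of \eqref{eq:H}.

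\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:main} contains the statements and a description of the strategy. A priori estimates, uniform in $\eps$, are derived in Section~\ref{sec:bounds}. In Section~\ref{sec:poly} we turn a hypothetical crystal into an isotropic random one. In Section~\ref{sec:LY} we prove the Lee--Yang theorem and deduce upper bounds on the density response. Section~\ref{sec:response} provides a conflicting lower bound, which proves the main theorem. Bragg peaks are treated in Section~\ref{sec:bragg}.

\section{Main results}\label{sec:main}

\noindent\textbf{Fock space.} Let $\cF$ be the fermionic Fock space over $L^2(\Lambda)$, with creation and annihilation operators $a^*(f)$, $a(f)$. The two species are described on $\cF\otimes\cF$. A bar denotes complex conjugation in position space. We write $p=-i\nabla$, so that $\bar p=-p$, and $\Lambda^*=(2\pi/L)\Z^3$. For a one-body operator $k$ we set
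\[
\bD(k)=d\Gamma(k)\otimes1+1\otimes d\Gamma(\bar k).
\]
The number operator is $\cN=\cN_\up+\cN_\dn=\bD(1)$. Given a chemical potential $\mu\in\R$, let
\[
\cH=\bD(h-\mu)-\bU,\qquad \bU=U\sum_{i,k}\delta(x_i-y_k).
\]
By Sobolev's inequality, $\bU$ is infinitesimally form bounded with respect to $\bD(h)$ in each sector $(N_\up,N_\dn)$. This defines $\cH$, and the trigonometric polynomials with finitely many particles are a form core.

A \emph{state} $\omega$ is a density matrix on $\cF\otimes\cF$ that commutes with $\cN_\up$ and $\cN_\dn$ and satisfies $\langle\bD(1+h)\rangle_\omega<\infty$. We denote its entropy by $S(\omega)$, its one-body density matrices by $\gamma_\sigma$, and its densities by $\rho_\sigma(x)$, for $\sigma\in\{\up,\dn\}$. At temperature $T\ge0$ we define
\[
\cG(\omega)=\langle\cH\rangle_\omega-TS(\omega),\qquad \cP_L=-\frac1{L^3}\inf_\omega\cG(\omega),\qquad \fe(\omega)=\frac{\cG(\omega)}{L^3}+\cP_L\geq0 .
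\]
Thus $\cP_L$ is the pressure and $\fe(\omega)$ is the excess free energy per volume. It vanishes for Gibbs states and, if $T=0$, for ground states. We measure the breaking of translation invariance by
\[
D_{\sigma,y}(\omega)=\frac1{L^3}\int_\Lambda|\rho_\sigma(x+y)-\rho_\sigma(x)|\,dx,\qquad y\in\R^3 .
\]

\begin{theorem}[Absence of crystallization]\label{thm:main}
Let $\alpha,\mu\in\R$. There is $\eps_0>0$ such that for all $T\geq0$, $\delta>0$ and $r>0$ there exist $C_\delta<\infty$ and $\eps_1\in(0,\eps_0]$ with the following property. If $0<\eps\leq\eps_1$ and $L$ is large enough, then every state $\omega$ satisfies
\begin{equation}\label{eq:main}
D_{\sigma,y}(\omega)\leq\delta+C_\delta\,\fe(\omega)\qquad\text{for }\sigma\in\{\up,\dn\}\text{ and }|y|\leq r .
\end{equation}
If $T>0$, one can take $\eps_1=\eps_0$.
\end{theorem}

The constant $C_\delta$ does not depend on $\eps$. The threshold for $L$ may depend on all parameters, including $\eps$, but not on $\omega$.

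The theorem applies to all states whose free energy is minimal up to $o(L^3)$. It therefore covers states selected by boundary fields or by a vanishing pinning potential, and it makes no assumption on the spatial pattern. In a translation invariant state, a crystal would instead be visible as a Bragg peak. Let $\hat\rho_\sigma(q)$ be the operator of multiplication by $\sum_ie^{iq\cdot x_i}$, where the sum runs over the particles with spin $\sigma$.

\begin{theorem}[Absence of Bragg peaks]\label{thm:bragg}
Let $\alpha,\mu\in\R$, $T\geq0$ and $q_0>0$. Define
\[
\mathfrak b(\eps)=\sup\ \limsup_{L\to\infty}\frac{\langle|\hat\rho_\sigma(q_L)|\rangle_{\omega_L}}{L^3},
\]
where the supremum is over $\sigma$, over all families of states with $\fe(\omega_L)\to0$, and over all bounded families $q_L\in\Lambda^*$ with $|q_L|\geq q_0$. Then
\[
\lim_{\eps\to0}\mathfrak b(\eps)=0 .
\]
If $T>0$, then $\mathfrak b(\eps)=0$ for all $\eps\le\eps_0$.
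\end{theorem}

\begin{remark}[Scope of the results]
The scattering length and the chemical potential stay fixed as $\eps\to0$, and their values are arbitrary. The zero-range limit is taken after the thermodynamic limit. We neither use nor prove that it agrees with the Skornyakov--Ter-Martirosyan form studied in \cite{Goto}. The coupling in \eqref{eq:H} is attractive for both signs of $a$, and the proof does not apply to the repulsive potentials of \cite{Gia}. Finally, \eqref{eq:main} concerns order on bounded length scales. It does not address macroscopic phase separation, and it does not prove superfluidity.
\end{remark}

\subsection{Strategy of the proof}

Suppose that a crystal has minimal free energy. Then a potential $tV$ adapted to it raises the pressure linearly in $t$. We give the crystal and $V$ a random position and orientation. The gain is unchanged, and the covariance of $V$ now decays like $1/|x|$.

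Next we add a pairing field of small strength $j$, at a cost $\mathcal O(j)$. By the Lee--Yang theorem the pressure becomes analytic in a strip $|\im t|<j/2$. The linear gain is still there for $t\gg j$, so some Taylor coefficient at $t=0$ is large. A version of Marcinkiewicz's theorem shows that the second one must be: the linear response to $V$ is at least $c/j$.

The Lee--Yang theorem also shows that the response kernel $K$ satisfies $\|K\|_1\leq C/j$. Since the covariance of $V$ decays, a fixed fraction of this mass has to sit at bounded distance, so that $\|K\|_\infty\geq c/j$. At $T>0$ this is impossible, because $\|K\|_\infty\leq C/T$.

At $T=0$ we let the potential move in imaginary time with a velocity $v$ such that $j\ll v\ll j^{1/2}$. Dragging a crystal costs only $\mathcal O(v^2)$, so the response remains of order $1/j$. But the motion cuts off the time integral in $K$, and we find $\|K\|_\infty\le C(jv)^{-1/2}\ll1/j$.

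\section{Useful bounds}\label{sec:bounds}

In this section and the next, $C$ denotes constants depending only on $\alpha,\mu,T$, while $C_\eps$ may also depend on $\eps$.

We often restrict quadratic forms to $\cF_M\otimes\cF_M$, where $\cF_M$ is the finite-dimensional Fock space over $\mathfrak h_M=\operatorname{span}\{e^{ip\cdot x}:p\in\Lambda^*,\,|p|\leq M\}$. Let $f_x\in\mathfrak h_M$ be the projection of $\delta_x$. It is a real function, and on $\cF_M\otimes\cF_M$
\begin{equation}\label{eq:UM}
\bU=U\int_\Lambda n_x\otimes n_x\,dx,\qquad n_x=a^*(f_x)a(f_x).
\end{equation}
The integrand is a trigonometric polynomial in $x$. Integrals of this kind are therefore equal to finite Riemann sums with positive weights.

The following lemma and its proof are those of \cite[Proposition 2.1]{Goto}, written for a general dispersion relation.

\begin{lemma}[Two-body stability implies stability]\label{lem:stab}
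Let $d:\Lambda^*\to(0,\infty)$ be bounded by a multiple of $1+h$. If $UL^{-3}\sum_{p}d(p)^{-1}\leq2$, then $\bU\leq\bD(d)$.
\end{lemma}

\begin{proof}
It suffices to work on $\cF_M\otimes\cF_M$. We identify $\psi\otimes\bar\phi$ with the operator $|\psi\rangle\langle\phi|$ on $\cF_M$. Then $\bD(d)-\bU$ acts as
\[
\mathcal LY=d\Gamma(d)\,Y+Y\,d\Gamma(d)-U\int_\Lambda n_xYn_x\,dx .
\]
By the Trotter formula, $e^{-s\mathcal L}$ maps positive operators to positive operators for $s\ge0$. Let $X=\bigoplus_n(d^{-1})^{\otimes n}$, which is positive definite. From $a(f)X^{1/2}=X^{1/2}a(d^{-1/2}f)$ we get
\[
d\Gamma(d)X=Xd\Gamma(d)=\int_\Lambda a^*(f_x)Xa(f_x)\,dx,\qquad a(f_x)Xa^*(f_x)\leq\|d^{-1/2}f_x\|^2X\leq\frac2UX .
\]
Hence $\mathcal LX\geq0$, and so $0\le e^{-s\mathcal L}X\leq X$. Every Hermitian $Y$ lies between two multiples of $X$. It follows that $e^{-s\mathcal L}$ stays bounded as $s\to\infty$. Since $\mathcal L$ is self-adjoint, $\mathcal L\geq0$.
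\end{proof}

The kinetic energy is not bounded uniformly in $\eps$. We use instead
\[
\bK=\bD(1+|p|^{1/2}).
\]
We also have to control the failure of Galilean invariance caused by the quartic term in $h$. For $|\theta|\leq1/2$, let $b\in(2\pi/L)\Z$ be a point closest to $\theta/2$, and put
\begin{align}
g_\theta(p)&=h(p-be_1)+\theta(p_1-b)+\theta^2/4-h(p)\label{eq:gtheta}\\
&=(\theta-2b)p_1+(b-\theta/2)^2+\eps^2\big(|p-be_1|^4-|p|^4\big).\notag
\end{align}
Note that $g_0=0$.

\begin{lemma}[Uniform lower bound]\label{lem:apriori}
There is $\eps_0\in(0,1/8]$, depending only on $\alpha$, such that for $\eps\leq\eps_0$, for $L$ large enough depending on $\eps$, and for all $|\theta|\leq1/2$,
\begin{equation}\label{eq:lower}
\cH+\eps^{-1/3}\,\bD(g_\theta)\geq3\bK-CL^3 .
\end{equation}
\end{lemma}

\begin{proof}
We take $\eps_0$ so small that $U>0$. Let $d_0=h-4|p|^{1/2}+\lambda$ with $\lambda\geq8$, so that $d_0\geq(h+\lambda)/2$. By dominated convergence,
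\[
\lim_{\eps\to0}\int_{\R^3}\Big(\frac1{d_0}-\frac1h\Big)dp=\int_{\R^3}\frac{4|p|^{1/2}-\lambda}{|p|^2(|p|^2-4|p|^{1/2}+\lambda)}\,dp .
\]
The right side tends to $-\infty$ as $\lambda\to\infty$. In view of \eqref{eq:U}, we can fix $\lambda=\lambda(\alpha)$ such that $(2\pi)^{-3}\int d_0^{-1}\leq2/U-2$ for all small $\eps$.

Let $g=\eps^2(|p-be_1|^4-|p|^4)$, where $|b|\le1$. We have
\[
|g|\leq C\eps^2(1+|p|)^3\leq C\eps d_0,\qquad|g(p)+g(-p)|\leq C\eps^2d_0(p),\qquad\int d_0^{-1}\leq C/\eps .
\]
We expand $(d_0+\eps^{-1/3}g)^{-1}$ to first order in $g$. The odd part of $g$ integrates to zero, so
\[
\int_{\R^3}\Big(\frac1{d_0+\eps^{-1/3}g}-\frac1{d_0}\Big)dp\leq C\big(\eps^{5/3}+\eps^{4/3}\big)\int d_0^{-1}\leq C\eps^{1/3}.
\]
Now fix a small $\eps$ and let $d=d_0+\eps^{-1/3}g_\theta$. The difference $g_\theta-g$ is bounded by $Cd_0/L$. The functions $(d_0+\eps^{-1/3}g)^{-1}$ are equicontinuous and bounded by $C_\eps(1+|p|)^{-4}$, so their Riemann sums converge uniformly in $b$. Hence $d$ satisfies the assumption of Lemma~\ref{lem:stab} for large $L$. The left side of \eqref{eq:lower} is therefore at least
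\[
\bD(4|p|^{1/2}-\lambda-\mu)=3\bK+\bD(|p|^{1/2}-\lambda-\mu-3),
\]
and the last term is at least $-CL^3$ by the Pauli principle.
\end{proof}

From now on $\eps\leq\eps_0$, and all side lengths are large enough for Lemma~\ref{lem:apriori}. Comparison with the ideal gas with Hamiltonian $\bK$ gives
\begin{equation}\label{eq:entropy}
\max(T,1)\,S(\omega)\leq\langle\bK\rangle_\omega+CL^3 .
\end{equation}
We combine this with \eqref{eq:lower} for $\theta=0$ and use the vacuum as a trial state. The result is
\begin{equation}\label{eq:Kbound}
0\leq\cP_L\leq C,\qquad\langle\bK\rangle_\omega+|\langle\cH\rangle_\omega|\leq C(1+\fe(\omega))L^3 .
\end{equation}
Lemma~\ref{lem:stab} with $d=h/2+C_\eps$ then yields
\begin{equation}\label{eq:kinbound}
\langle\bD(1+h)+\bU\rangle_\omega\leq C_\eps(1+\fe(\omega))L^3 .
\end{equation}

\section{Reduction to an isotropic random potential}\label{sec:poly}

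For $k_0\ge1$, let $\Pi$ be the projection in $L^2(\Lambda)$ onto the momenta $|p|\leq k_0$. A function on $\R^3$ is regarded as a function on $\Lambda$ by restriction to $[0,L)^3$. We write $\E$ for expectations.

\begin{proposition}[Random crystal]\label{pro:poly}
Let $\delta,r>0$. There is $k_0=k_0(\alpha,\mu,T,\delta)$ such that for all $\eps\leq\eps_0$ and $j\in(0,1]$ there is $\ell_0$ with the following property. Suppose that on a torus of side $\ell\geq\ell_0$ some state $\omega$ satisfies
\begin{equation}\label{eq:hyp}
\fe(\omega)\leq j\qquad\text{and}\qquad D_{\up,y}(\omega)\geq\delta\quad\text{for some }|y|\leq r .
\end{equation}
Then there is a random function $V:\R^3\to[-2,2]$ with
\begin{equation}\label{eq:cov}
\E V(x)=0,\qquad|\E V(x)V(x')|\leq\frac{2r}{|x-x'|},
\end{equation}
and for all large $L$ there is a random state $\omega_L$ on $\Lambda$ with
\begin{equation}\label{eq:trial}
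\E\,\fe(\omega_L)\leq2j,\qquad\E\tr\big(\Pi V\Pi\,\gamma_\up^{\omega_L}\big)\geq\frac\delta4L^3 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: from the torus to a cube.} We use the unfolding of \cite{Rob}. Let $\ell'=\ell+2$ and $Q=[0,\ell')^3$. Choose a smooth $\varphi$ with compact support in the interior of $Q$, such that $0\le\varphi\le1$ and $\sum_{n\in\Z^3}\varphi(x+n\ell)^2=1$. We can arrange that $\varphi=1$ at points of $Q$ at distance at least $2$ from $\partial Q$, and that the derivatives of $\varphi$ are bounded uniformly in $\ell$. The map $f\mapsto\varphi f$ is an isometry from $L^2((\R/\ell\Z)^3)$ into $L^2(Q)$.

Let $\omega$ be any state on the torus of side $\ell$ with $\fe(\omega)\le1$. Translate it by a uniformly distributed vector $z$, and let $\rho_z$ be the resulting spin-up density. Let $\tilde\omega_z$ be the image of the translated state under the second quantization of the isometry. It has the same entropy and the same particle numbers as $\omega$, and its spin-up density is $\varphi^2\rho_z$.

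The energy is linear in the state, so its average over $z$ can be computed with the translation average of $\omega$. A normalized plane wave of momentum $p$ is mapped to a function whose kinetic energy is at most $h(p)+C(1+|p|^2)/\ell$. The expectation of $\bU$ is multiplied by $\ell^{-3}\int\varphi^4\geq1-C/\ell$. By \eqref{eq:kinbound},
\begin{equation}\label{eq:cube}
\E\,\cG(\tilde\omega_z)\leq\cG(\omega)+C_\eps\ell^2 .
\end{equation}

\emph{Step 2: filling a large torus.} Let $w$ be uniform in $Q$ and let $R$ be Haar distributed in $SO(3)$, with $z,w,R$ independent. The cubes $R(Q+w+n\ell')$, $n\in\Z^3$, tile $\R^3$. In each of those contained in $(0,L)^3$ we place a moved copy of $\tilde\omega_z$, and we leave the rest of $\Lambda$ empty. Let $\omega_L$ be the resulting product state.

The number of cubes used is $(L/\ell')^3(1+\mathcal O(\ell/L))$. The Hamiltonian is local and invariant under rigid motions, so each cube contributes $\cG(\tilde\omega_z)$. Therefore
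\begin{equation}\label{eq:glue}
\limsup_{L\to\infty}L^{-3}\,\E\,\cG(\omega_L)\leq\fe(\omega)-\cP_\ell+C_\eps/\ell .
\end{equation}
Letting $\fe(\omega)\to0$ shows that $\liminf_L\cP_L\geq\cP_\ell-C_\eps/\ell$. Hence $\cP_L$ converges as $L\to\infty$. For the state in \eqref{eq:hyp}, the first bound in \eqref{eq:trial} now follows from \eqref{eq:glue}, provided $\ell_0$ is large.

\emph{Step 3: the potential.} Let $F^\circ_z(x)=\operatorname{sign}(\rho_z(x+y)-\rho_z(x))$, which is $\ell$-periodic. Let $F_z$ be the $\ell'$-periodic function that agrees with $F^\circ_z$ on $Q$. Define
\[
V_z(x)=F_z(x-y)-F_z(x),\qquad V(x)=V_z(R^{-1}x-w).
\]
Since $V_z$ has mean zero, $\E V(x)=0$. The Fourier coefficients of $F_z$ satisfy $\sum_q|\hat F_z(q)|^2\leq1$. Averaging first over $w$ and then over $R$ gives
\[
\E V(x)V(x')=\E\sum_{q\neq0}|\hat F_z(q)|^2\,|e^{iq\cdot y}-1|^2\,\frac{\sin(|q||x-x'|)}{|q||x-x'|}.
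\]
As $|e^{iq\cdot y}-1|^2\leq2r|q|$, this proves \eqref{eq:cov}.

Let $V_z^\circ$ be defined like $V_z$, with $F_z^\circ$ in place of $F_z$. Then $\int_Q V^\circ_z\varphi^2\rho_z=\ell^3D_{\up,y}(\omega)\geq\delta\ell^3$. On $Q$ the functions $V_z$ and $V^\circ_z$ differ only within distance $r$ of the boundary, and $\E\rho_z(x)\leq C$ by \eqref{eq:Kbound}. Thus $\E\int_Q V_z\varphi^2\rho_z\geq\delta\ell^3-Cr\ell^2$. For large $\ell_0$ and $L$ we obtain, with $\gamma=\gamma_\up^{\omega_L}$,
\[
\E\tr(V\gamma)\geq\delta L^3/2 .
\]
Finally, the Cauchy--Schwarz inequality gives
\[
|\tr((V-\Pi V\Pi)\gamma)|\leq4(\tr\gamma)^{1/2}(\tr(1-\Pi)\gamma)^{1/2}\leq4k_0^{-1/4}\langle\bK\rangle_{\omega_L}.
\]
By \eqref{eq:Kbound}, the expectation of the right side is at most $Ck_0^{-1/4}L^3$. We choose $k_0$ such that $Ck_0^{-1/4}\leq\delta/4$.
\end{proof}

\section{The gas in a pairing field}\label{sec:LY}

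We fix $\delta$, $r$ and the corresponding $k_0$. In this section and the next, the constants $c,C$ may depend on $\alpha,\mu,T,\delta,r$. They never depend on $j$, $\eps$, $L$ or $M$.

Let $\pi_x=\Pi\delta_x$, a real function with $\|\pi_x\|\leq C$. We introduce the local pair field and the local density,
\[
B_x=a(\pi_x)\otimes a(\pi_x)+a^*(\pi_x)\otimes a^*(\pi_x),\qquad O_x=\bD(|\pi_x\rangle\langle\pi_x|).
\]
Both have norm at most $C$. Put $\bB=\int_\Lambda B_x\,dx$. For $j\in(0,1]$, $A\in\mathbb C$ and complex $W\in L^\infty(\Lambda)$ we define
\begin{equation}\label{eq:HAW}
\cH(A,W)=\cH+\bD(Ap_1)-j\bB-\int_\Lambda W(x)O_x\,dx,\qquad Z(A,W)=\tr e^{-\beta\cH(A,W)} .
\end{equation}
Here $0<\beta<\infty$, and all operators are restricted to $\cF_M\otimes\cF_M$ with $k_0\le M<\infty$. When $Z(A,W)\neq0$, we write $\langle X\rangle_{A,W}=\tr(Xe^{-\beta\cH(A,W)})/Z(A,W)$.

Let $\bP_\sigma$ be the first component of the momentum of the species $\sigma$, and let $\bP=\bP_\up+\bP_\dn$. For $A=\theta+iv$ we have
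\[
\bD(Ap_1)=\theta(\bP_\up-\bP_\dn)+iv\bP .
\]
Thus $v$ is the velocity, in imaginary time, of the potential relative to the gas.

\begin{definition}
We call $A=\theta+iv$ admissible if $\beta v\in L\Z$.
\end{definition}

The operator $\bP$ commutes with $\cH(\theta,0)$, and $e^{-i\beta v\bP}=1$ if $A$ is admissible. In this case
\begin{equation}\label{eq:adm}
e^{-\beta\cH(A,0)}=e^{-\beta\cH(\theta,0)},
\end{equation}
so $\langle\cdot\rangle_{A,0}$ is an ordinary Gibbs state. We shall also use
\begin{equation}\label{eq:ridge}
|\tr e^{X+iY}|\leq\tr e^X\qquad\text{for Hermitian matrices }X,Y,
\end{equation}
which follows from the Trotter formula and H\"older's inequality.

\subsection{Spin-reflection positivity}

For real $W$, let $Z_\up(W)$ be defined like $Z(0,W)$, with the potential $\Pi W\Pi$ acting on the spin-up particles only.

\begin{lemma}\label{lem:RP}
Let $W$ be real. Then $Z(A,W)\geq0$, the function $A\mapsto\log Z(A,W)$ is subharmonic on $\mathbb C$, and
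\begin{equation}\label{eq:CS}
Z_\up(W)^2\leq Z(0,W)\,Z(0,0).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf H=d\Gamma(h-\mu+Ap_1-\Pi W\Pi)$. By \eqref{eq:UM} we can write
\[
\cH(A,W)=\mathsf H\otimes1+1\otimes\overline{\mathsf H}-\sum_iY_i\otimes\overline{Y_i}
\]
with finitely many operators $Y_i$ that do not depend on $A$ or $W$. The Trotter formula gives
\[
Z(A,W)=\lim_{n\to\infty}\tr\Big[\big(e^{-\beta\mathsf H/n}\otimes\overline{e^{-\beta\mathsf H/n}}\big)\Big(1+\frac\beta n\sum_iY_i\otimes\overline{Y_i}\Big)\Big]^n=\lim_{n\to\infty}\sum_\nu|\phi_{n,\nu}(A,W)|^2,
\]
locally uniformly in $A$. Here each $\phi_{n,\nu}$ is the trace over $\cF_M$ of a product of factors $e^{-\beta\mathsf H/n}$ and $(\beta/n)^{1/2}Y_i$. It is entire in $A$, and this proves the first two claims. In the same way $Z_\up(W)=\lim_n\sum_\nu\phi_{n,\nu}(0,W)\overline{\phi_{n,\nu}(0,0)}$, and \eqref{eq:CS} is the Cauchy--Schwarz inequality.
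\end{proof}

\subsection{The Lee--Yang theorem}

We need a version of the theorem of \cite{RMZT} that allows complex, position-dependent potentials. We give a direct proof. It uses the following special case of the Lieb--Sokal lemma \cite{LS}.

\begin{lemma}\label{lem:LS}
Suppose that $F_0+\zeta F_1+\zeta'F_2+\zeta\zeta'F_3\neq0$ whenever $\re\zeta\ge0$ and $\re\zeta'\geq0$. Then $F_0+sF_3\neq0$ for all $s>0$.
\end{lemma}

\begin{proof}
Suppose that $F_0=-sF_3$. Since $F_0\neq0$, we may normalize $F_3=1$. If $F_1F_2\neq0$, take $\zeta^2=-sF_2/F_1$ with $\re\zeta\geq0$, and $\zeta'=s/\zeta$. If $F_1=0$, take $\zeta>|F_2|$ and $\zeta'=s/(\zeta+F_2)$. The case $F_2=0$ is symmetric. In each case we have found a forbidden zero.
\end{proof}

\begin{proposition}[Lee--Yang theorem]\label{pro:LY}
Let $A$ be admissible and $\|\im W\|_\infty<j$. Then $Z(A,W)\neq0$, and
\begin{equation}\label{eq:herglotz}
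\re\,\langle B_x\pm iO_x\rangle_{A,W}\geq0\qquad\text{for all }x\in\Lambda .
\end{equation}
\end{proposition}

\begin{proof}
Let $e_1,e_2,\dots$ be a real orthonormal basis of $\mathfrak h_M$, and let $\Xi=(-1)^{d\Gamma(1)}$. The operators $c_{i\up}=\Xi a(e_i)\otimes1$ and $c_{i\dn}=\Xi\otimes a(e_i)$ satisfy the canonical anticommutation relations, and $c_{k\dn}c_{i\up}=a(e_i)\otimes a(e_k)$. Let $\psi=((c_{i\up})_i,(c_{i\dn}^*)_i)$. For a matrix $m$ on $\mathfrak h_M\oplus\mathfrak h_M$, set $\mathsf q(m)=\sum_{i,k}\psi_i^*m_{ik}\psi_k$. The components of $\psi$ again satisfy the anticommutation relations. Therefore
\begin{equation}\label{eq:det}
\tr\big(e^{\mathsf q(m_1)}\cdots e^{\mathsf q(m_n)}\big)=\det(1+G),\qquad G=e^{m_1}\cdots e^{m_n}.
\end{equation}

Let $\mathsf J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. We call $m$ \emph{expanding} if $\mathsf Jm+m^*\mathsf J\geq0$. In that case $(e^m)^*\mathsf Je^m\geq\mathsf J$, and a strict inequality in the first condition gives a strict inequality in the second. If all $m_i$ are expanding and one of them strictly so, then $G^*\mathsf JG>\mathsf J$. Hence $-1$ is not an eigenvalue of $G$, and \eqref{eq:det} does not vanish. We use three families of expanding matrices.

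(i) Let $k=h-\mu+Ap_1$. Up to an additive constant, $-\cH(A,W)=\mathsf q(m_0)+\bU$, where
\[
m_0=\begin{pmatrix}-k+\Pi W\Pi&j\Pi\\ j\Pi&k^*-\Pi W\Pi\end{pmatrix},\qquad
\mathsf Jm_0+m_0^*\mathsf J=2\,\Pi\begin{pmatrix}j&-i\im W\\ i\im W&j\end{pmatrix}\Pi\geq0 .
\]
Thus $m_0+\mathsf J/n$ is strictly expanding for every $n\geq1$.

(ii) Let $\Delta_x=a(f_x)\otimes a(f_x)$, so that $n_x\otimes n_x=\Delta_x^*\Delta_x$. If $\re\zeta\geq0$, both $1+\zeta\Delta_x$ and $1+\zeta\Delta_x^*$ have the form $e^{\mathsf q(m)}$ with $m$ expanding. Indeed, $\mathsf Jm$ is block diagonal, with blocks $\zeta|f_x\rangle\langle f_x|$ and $0$.

(iii) We have $B_x\pm iO_x=\mathsf q(m_\pm)\pm i\|\pi_x\|^2$, where
\[
m_\pm=\begin{pmatrix}\pm i&1\\1&\mp i\end{pmatrix}\otimes|\pi_x\rangle\langle\pi_x|,\qquad\mathsf Jm_\pm\geq0 .
\]
The matrix $m_\pm$ has rank one and trace zero, so $\mathsf q(m_\pm)^2=0$. Hence $1+z\mathsf q(m_\pm)=e^{\mathsf q(zm_\pm)}$, and $zm_\pm$ is expanding for $\re z\geq0$.

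Write $\bU=\sum_is_i\Delta_{x_i}^*\Delta_{x_i}$ with $s_i>0$, and consider
\[
\Phi_n(z,W)=\tr\Big\{(1+z\mathsf q(m_\pm))\Big[e^{\frac\beta n\mathsf q(m_0+\mathsf J/n)}\prod_i\Big(1+\frac{\beta s_i}n\Delta_{x_i}^*\Delta_{x_i}\Big)\Big]^n\Big\},\qquad\re z\geq0 .
\]
Replace every interaction factor by $(1+\zeta\Delta_{x_i}^*)(1+\zeta'\Delta_{x_i})$, using new variables $\zeta,\zeta'$ for each occurrence. By (i)--(iii), the resulting trace is nonzero when all variables have nonnegative real part. We restore the interaction factors one at a time with Lemma~\ref{lem:LS}, and conclude that $\Phi_n(z,W)\neq0$.

As $n\to\infty$, $\Phi_n$ converges locally uniformly to $\tr[(1+z\mathsf q(m_\pm))e^{-\beta\cH(A,W)}]$, up to a nonvanishing factor. We first set $z=0$ and apply Hurwitz's theorem to $s\mapsto\Phi_n(0,sW)$ on the convex open set $\{s\in\mathbb C:\|\im(sW)\|_\infty<j\}$. The limit is nonzero at $s=0$ by \eqref{eq:adm}. Hence $Z(A,W)\neq0$.

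Hurwitz's theorem in the variable $z$ now shows that $1+z\langle\mathsf q(m_\pm)\rangle_{A,W}\neq0$ for $\re z>0$. This means that $\re\langle\mathsf q(m_\pm)\rangle_{A,W}\geq0$, which is \eqref{eq:herglotz}.
\end{proof}

\subsection{Bounds for the density response}

\begin{lemma}\label{lem:bounded}
Suppose either that $A=0$ and $W_0$ is real, or that $A$ is admissible and $W_0=0$. Then $|\langle O_x\rangle_{A,W}|\leq C$ whenever $\|W-W_0\|_\infty\leq j/2$.
\end{lemma}

\begin{proof}
The functions $F_\pm(s)=\langle B_x\pm iO_x\rangle_{A,W_0+s(W-W_0)}$ are holomorphic for $|s|<2$ and have nonnegative real part. By Carath\'eodory's inequality, $|F_\pm(1)|\leq3|F_\pm(0)|$. In both cases $\langle\cdot\rangle_{A,W_0}$ is a Gibbs state, so $|F_\pm(0)|\leq C$.
\end{proof}

For admissible $A$ we define the response kernel $K_A$ by
\[
\frac{d}{ds}\langle O_x\rangle_{A,sW}\Big|_{s=0}=\int_\Lambda K_A(x-x')W(x')\,dx' .
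\]
By Duhamel's formula,
\begin{equation}\label{eq:duhamel}
K_A(x-x')=\frac1{Z(A,0)}\int_0^\beta\tr\big(O_xe^{-s\cH(A,0)}O_{x'}e^{-(\beta-s)\cH(A,0)}\big)\,ds-\beta\langle O_x\rangle_{A,0}^2 .
\end{equation}

\begin{proposition}[Bounds for $K_A$]\label{pro:K}
Let $A=\theta+iv$ be admissible. Then $\|K_A\|_{1}\leq C/j$. Moreover,
\[
\|K_A\|_\infty\leq C\beta\quad\text{if }v=0,\qquad\quad\|K_A\|_\infty\leq\frac C{\sqrt{j|v|}}\quad\text{if }v\neq0\text{ and }L\geq\sqrt{|v|/j}.
\]
\end{proposition}

\begin{proof}
Lemma~\ref{lem:bounded} and Cauchy's estimate give $|\int K_A(x-x')W(x')\,dx'|\leq C\|W\|_\infty/j$ for all $W$. This is the $L^1$ bound. The bound for $v=0$ follows from \eqref{eq:duhamel} and H\"older's inequality.

Let $v\neq0$. For $q\in\Lambda^*$, put $\hat O_q=\int e^{iq\cdot x}O_x\,dx$ and $\hat K_A(q)=\int e^{-iq\cdot x}K_A(x)\,dx$. Both vanish for $|q|>2k_0$, and $|\hat K_A(q)|\leq C/j$. Take a joint eigenbasis $|m\rangle$ of $\cH(\theta,0)$ and $\bP$, with energies $E_m$. The operator $\hat O_q$ raises $\bP$ by $q_1$, and $e^{-i\beta v\bP}=1$. For $q_1\neq0$, formula \eqref{eq:duhamel} therefore gives
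\[
\hat K_A(q)=\frac1{L^3Z(A,0)}\sum_{m,n}|\langle n|\hat O_q|m\rangle|^2\,\frac{e^{-\beta E_m}-e^{-\beta E_n}}{E_n-E_m+ivq_1},\qquad|\hat K_A(q)|\leq\frac{\langle\hat O_q^*\hat O_q+\hat O_q\hat O_q^*\rangle_{A,0}}{L^3|vq_1|}.
\]
By Parseval's identity, $\sum_q\hat O_q^*\hat O_q=\sum_q\hat O_q\hat O_q^*=L^3\int O_x^2\,dx\leq CL^6$. Let $s\geq1/L$. We use the bound $C/j$ for $|q_1|\leq s$ and the last estimate for $|q_1|>s$. This yields
\[
\|K_A\|_\infty\leq\frac1{L^3}\sum_q|\hat K_A(q)|\leq\frac{Cs}j+\frac C{|v|s}.
\]
We choose $s=\sqrt{j/|v|}$.
\end{proof}

Now let $V$ be a random function with values in $[-2,2]$ that satisfies \eqref{eq:cov}. We define the averaged pressure
\[
u(A,t)=\frac1{\beta L^3}\,\E\log Z(A,tV).
\]
For real $t$ it is defined for all $A$, with values in $[-\infty,\infty)$. For admissible $A$ it extends holomorphically to $|\im t|<j/2$, by Proposition~\ref{pro:LY}. Primes will denote derivatives in $t$.

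\begin{proposition}[Upper bound on the response]\label{pro:upper}
Let $A$ be admissible. Then $u'(A,0)=0$,
\begin{equation}\label{eq:taylor}
\Big|u(A,t)-u(A,0)-\frac{t^2}2u''(A,0)\Big|\leq\frac{C|t|^3}{j^2}\qquad\text{for }|t|\leq j/8,
\end{equation}
and
\begin{equation}\label{eq:upper}
j\,|u''(A,0)|\leq C\big(j\|K_A\|_\infty\big)^{1/3}.
\end{equation}
Moreover, $|u'(0,t)|\leq C$ in the whole strip $|\im t|\leq j/4$.
\end{proposition}

\begin{proof}
We have $u'(A,t)=L^{-3}\,\E\int V(x)\langle O_x\rangle_{A,tV}\,dx$. This vanishes at $t=0$, because $\E V(x)=0$. By Lemma~\ref{lem:bounded} it is bounded by $C$ for $|t|\leq j/4$, and for $|\im t|\leq j/4$ if $A=0$. Cauchy's estimate gives \eqref{eq:taylor}.

Differentiating once more,
\[
u''(A,0)=\frac1{L^3}\iint_{([0,L)^3)^2}\E[V(x)V(x')]\,K_A(x-x')\,dx\,dx' .
\]
The Euclidean distance is at least the distance $|\cdot|_\Lambda$ on the torus. So \eqref{eq:cov} implies, for every $\xi>0$,
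\[
|u''(A,0)|\leq2r\int_\Lambda\frac{|K_A(x)|}{|x|_\Lambda}\,dx\leq C\xi^2\|K_A\|_\infty+\frac C{\xi j}.
\]
Optimizing over $\xi$ gives \eqref{eq:upper}.
\end{proof}

\section{The response of a crystal}\label{sec:response}

In this section we prove Theorem~\ref{thm:main}. We assume that \eqref{eq:hyp} holds for some $\ell\geq\ell_0$, and take $V$ and $\omega_L$ from Proposition~\ref{pro:poly}. The number $j$ in \eqref{eq:hyp} is also used as the strength of the pairing field. We choose
\begin{equation}\label{eq:beta}
\beta=1/T\quad\text{if }T>0,\qquad\qquad\beta=L/v_0\ \text{ with }\ v_0=j^{3/4}\quad\text{if }T=0 .
\end{equation}
We write $o(1)$ for quantities that vanish when first $M\to\infty$ and then $L\to\infty$, with $j$, $\eps$ and $\ell$ fixed. For real $A$ and $W$, the min-max principle shows that the partition functions increase, as $M\to\infty$, to those of the operators without cutoff. The latter are finite by Section~\ref{sec:bounds}.

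\subsection{From nonlinear to linear response}

The next lemma is a local form of Marcinkiewicz's theorem \cite{Mar}. That a zero-free region forces the variance to control all higher cumulants is also the main idea of \cite{MiS}.

\begin{lemma}\label{lem:marc}
For all $C_0,x_0>0$ there is $c_0>0$ with the following property. Let $f$ be holomorphic in the strip $|\im z|<1/4$ and real on $\R$. Suppose that
\[
f(0)=f'(0)=0,\qquad|f'(z)|\leq C_0,\qquad\re f(z)\leq f(\re z),\qquad f(x_0)\geq1 .
\]
Then $f''(0)\geq c_0$.
\end{lemma}

\begin{proof}
By Montel's theorem these functions form a compact set. It thus suffices to show that $f''(0)>0$ for each of them. Since $f\not\equiv0$, we have $f(z)=f_nz^n+\mathcal O(z^{n+1})$ with $n\geq2$ and $f_n\in\R\setminus\{0\}$. The inequality $\re f(z)\leq f(\re z)$ implies
\[
f_n\cos(n\phi)\leq f_n\cos^n\phi\qquad\text{for all }\phi\in\R .
\]
The choice $\phi=\pi/n$ shows that $f_n>0$. The choice $\phi=2\pi/n$ then gives $\cos^n(2\pi/n)\geq1$, which forces $n=2$.
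\end{proof}

\begin{proposition}[Lower bound on the response]\label{pro:lower}
For large $L$, and then large $M$, we have $j\,u''(0,0)\geq c>0$.
\end{proposition}

\begin{proof}
We first claim that
\[
u(0,0)\leq\cP_L+Cj+o(1).
\]
For $T>0$ this follows from $\|\bB\|\leq CL^3$. For $T=0$ we use in addition that $S(\omega)\leq\langle\cH\rangle_\omega+CL^3$, by \eqref{eq:lower} and \eqref{eq:entropy}. This gives $\langle\cH\rangle_\omega-S(\omega)/\beta\geq-(\cP_L+C/\beta)L^3$ for $\beta\geq1$.

Next we apply the Gibbs variational principle with the trial state $\omega_L$. By \eqref{eq:trial} and monotone convergence, for each $t\geq0$,
\[
\lim_{M\to\infty}\frac1{\beta L^3}\,\E\log Z_\up(tV)\geq\cP_L-Cj+\frac{\delta t}4 .
\]
Together with \eqref{eq:CS}, the last two estimates yield
\[
u(0,t)-u(0,0)\geq\frac{\delta t}2-C_1j-o(1)
\]
with a constant $C_1$ independent of $j$ and $\eps$.

Consider $f(z)=(u(0,jz)-u(0,0))/j$ and $x_0=2(C_1+2)/\delta$. Then $f(x_0)\geq1$ for large $L$ and $M$. The inequality $\re f(z)\leq f(\re z)$ follows from \eqref{eq:ridge}. The other assumptions of Lemma~\ref{lem:marc} are contained in Proposition~\ref{pro:upper}. Since $f''(0)=ju''(0,0)$, the proof is complete.
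\end{proof}

\subsection{Galilean invariance}

In this subsection $T=0$, and $L$ is so large that $\beta\geq1$. We show that the response survives when the potential moves. The underlying fact is that dragging a system cannot cost more than the kinetic energy of its whole mass, as in Leggett's discussion of supersolids \cite{Leg}. The operator $\cH(A,W)$ is not self-adjoint, so the variational principle is not available. We replace it by subharmonicity, in the spirit of Herman's method \cite{Her}. This requires a bound for real values of $A$.

\begin{lemma}\label{lem:boost}
Uniformly in $|\theta|\leq1/2$,
\[
u(\theta,0)\leq u(0,0)+C\big(\theta^2+j^2+\eps^{1/3}\big)+o(1).
\]
\end{lemma}

\begin{proof}
Removing the cutoff $M$ increases the left side and changes $u(0,0)$ by $o(1)$. So we may work without cutoff. Let $b$ be as in \eqref{eq:gtheta}. We conjugate with the unitary operator that multiplies by $e^{ibx_1}$ for each spin-up particle and by $e^{-ibx_1}$ for each spin-down particle.

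This transformation leaves $\bU$ invariant and turns $\bD(h+\theta p_1)$ into $\bD(h+g_\theta-\theta^2/4)$. In the pairing term $\bB=\sum_{|p|\leq k_0}(\hat a_p\otimes\hat a_{-p}+\mathrm{h.c.})$ it shifts the ball of summation by $be_1$. This changes $\bB$ by at most $C(|\theta|+1/L)L^3$ in norm. Up to an error of norm $C(\theta^2+j^2+1/L)L^3$, the operator $\cH(\theta,0)$ is therefore unitarily equivalent to
\[
(1-s-\theta^2)\big(\cH-j\bB\big)+s\big(\cH+s^{-1}\bD(g_\theta)-j\bB\big)+\theta^2\big(\cH-\cN/4-j\bB\big),\qquad s=\eps^{1/3}.
\]
This is a convex combination, since $s\leq1/2$, and the pressure is a convex function of the Hamiltonian. The first bracket has pressure $u(0,0)\geq0$. By Lemma~\ref{lem:apriori}, the other two are bounded below by $\bK-CL^3$, so their pressure is at most $C$.
\end{proof}

By \eqref{eq:beta}, the points $\theta\pm iv_0$ with $\theta\in\R$ are admissible.

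\begin{proposition}[Moving the potential]\label{pro:move}
Let $v_0\leq1/4$ and $0\leq t\leq j$. Define
\[
\mathcal R(t)=\sup\big\{|u(A,t)-u(A,0)|:A=\theta\pm iv_0,\ |\theta|\leq1/2\big\}.
\]
Then
\[
u(0,t)-u(0,0)\leq\mathcal R(t)+C\big(v_0^2+j^2+\eps^{1/3}\big)+o(1).
\]
\end{proposition}

\begin{proof}
Let $\Omega=\{\theta+iv:|\theta|<1/2,\ |v|<v_0\}$, and let $\nu$ be its harmonic measure at the origin. By Lemma~\ref{lem:RP}, $\log Z(0,tV)\leq\int\log Z(A,tV)\,d\nu(A)$ for each realization of $V$. We take the expectation and use $\int(\theta^2-v^2)\,d\nu=0$. For every $\lambda>0$ this gives
\begin{equation}\label{eq:max}
u(0,t)\leq\sup_{A=\theta+iv\in\partial\Omega}\big[u(A,t)-\lambda(\theta^2-v^2)\big].
\end{equation}

On the vertical sides, \eqref{eq:ridge} and Lemma~\ref{lem:boost} show that
\[
u(A,t)\leq u(\theta,t)\leq u(\theta,0)+Ct\leq u(0,0)+C .
\]
There $\theta^2-v^2\geq3/16$. If $\lambda$ is a large constant, the bracket in \eqref{eq:max} is thus at most $u(0,0)$.

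On the horizontal sides, $u(A,0)=u(\theta,0)$ by \eqref{eq:adm}. By Lemma~\ref{lem:boost} the bracket is at most
\[
u(0,0)+\mathcal R(t)+(C-\lambda)\theta^2+\lambda v_0^2+C(j^2+\eps^{1/3})+o(1).
\]
The claim follows on fixing a sufficiently large constant $\lambda$.
\end{proof}

\subsection{The response of a crystal: conclusions}

We show that \eqref{eq:hyp} leads to a contradiction if $j$ is small enough and, in the case $T=0$, if $\eps$ is small enough as well.

\medskip
\noindent\textbf{Positive temperature.} We combine Propositions~\ref{pro:lower}, \ref{pro:upper} and~\ref{pro:K} at $A=0$ and obtain
\[
c\leq j\,u''(0,0)\leq C(j/T)^{1/3}.
\]
This is false for a suitable $j=j(\alpha,\mu,T,\delta,r)$, whatever the value of $\eps\leq\eps_0$.

\medskip
\noindent\textbf{Zero temperature.} Let $t=\tau j$ with $0<\tau\leq1/8$. By Proposition~\ref{pro:lower} and \eqref{eq:taylor},
\[
u(0,t)-u(0,0)\geq\Big(\frac c2\tau^2-C\tau^3\Big)j .
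\]
For $A=\theta\pm iv_0$, Proposition~\ref{pro:K} gives $j\|K_A\|_\infty\leq C(j/v_0)^{1/2}=Cj^{1/8}$. By \eqref{eq:taylor} and \eqref{eq:upper},
\[
\mathcal R(t)\leq C\big(\tau^2j^{1/24}+\tau^3\big)j .
\]
We insert both bounds into Proposition~\ref{pro:move}, divide by $j$, and let $M\to\infty$ and $L\to\infty$. The result is
\[
\frac c2\,\tau^2\leq C\Big(\tau^3+j^{1/24}+\frac{\eps^{1/3}}j\Big).
\]
Here $c$ and $C$ do not depend on $\tau$, $j$ or $\eps$. We choose first $\tau$, then $j$, and then $\eps_1$, such that this inequality fails for all $\eps\leq\eps_1$.

\medskip
In both cases we have found $j>0$, independent of $\eps\leq\eps_1$, with the following property. On every torus of side at least $\ell_0$, the condition $\fe(\omega)\leq j$ implies $D_{\up,y}(\omega)<\delta$ for all $|y|\leq r$. If instead $\fe(\omega)>j$, then \eqref{eq:Kbound} gives
\[
D_{\up,y}(\omega)\leq2L^{-3}\langle\cN\rangle_\omega\leq C(1+\fe(\omega))\leq\frac{2C}j\,\fe(\omega).
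\]
The same holds for spin down, by symmetry. This proves Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem \ref{thm:bragg}}\label{sec:bragg}

The idea is to perform a weak measurement of the sign of the density wave. Its cost in free energy is bounded, and each outcome is a state to which Theorem~\ref{thm:main} applies.

Let $\delta>0$ and $r=\pi/q_0$, and let $\eps\leq\eps_1$. Write $\omega=\omega_L$ and $q=q_L$. Let $X$ be the real or the imaginary part of $\hat\rho_\sigma(q)$. Define
\[
\chi_\pm=\Big(\frac{1\pm\tanh(X/\delta L^3)}2\Big)^{1/2},\qquad w_\pm=\langle\chi_\pm^2\rangle_\omega,\qquad\omega_\pm=w_\pm^{-1}\chi_\pm\,\omega\,\chi_\pm .
\]
The $\chi_\pm$ are symmetric functions of the particle positions, and $\chi_+^2+\chi_-^2=1$. Their first and second derivatives with respect to the position of any one particle are $\mathcal O(L^{-3})$, with constants depending on $\delta$ and $\sup_L|q_L|$. The Leibniz rule and \eqref{eq:kinbound} give
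\[
\sum_\pm w_\pm\langle\cH\rangle_{\omega_\pm}\leq\langle\cH\rangle_\omega+\mathcal O(L^{-3})\langle\bD(1+h)\rangle_\omega=\langle\cH\rangle_\omega+\mathcal O(1).
\]
The map $\omega\mapsto\sum_\pm\chi_\pm\omega\chi_\pm$ is a unital channel, so it does not decrease the entropy. Hence
\[
\sum_\pm w_\pm S(\omega_\pm)\geq S\Big(\sum_\pm w_\pm\omega_\pm\Big)-\log2\geq S(\omega)-\log2 .
\]
It follows that $\sum_\pm w_\pm\fe(\omega_\pm)\to0$ as $L\to\infty$.

Translation by $y=\pi q/|q|^2$ changes the sign of $e^{iq\cdot x}$, and $|y|\leq r$. Therefore $|\langle X\rangle_{\omega_\pm}|\leq\frac12L^3D_{\sigma,y}(\omega_\pm)$. Using $|s|\leq s\tanh s+1$ and Theorem~\ref{thm:main}, we obtain
\[
\frac{\langle|X|\rangle_\omega}{L^3}\leq\delta+\frac{w_+\langle X\rangle_{\omega_+}-w_-\langle X\rangle_{\omega_-}}{L^3}\leq\frac{3\delta}2+\frac{C_\delta}2\sum_\pm w_\pm\fe(\omega_\pm).
\]
Adding the bounds for the real and the imaginary part gives $\mathfrak b(\eps)\leq3\delta$ for all $\eps\leq\eps_1$. Since $\delta$ is arbitrary, and $\eps_1=\eps_0$ when $T>0$, the theorem follows.\qed

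\end{document}
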